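\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newenvironment{definition}{\medskip\par\noindent{\bf Definition.}\enspace}{\medskip\par}
\newenvironment{remark}{\medskip\par\noindent{\bf Remark.}\enspace}{\medskip\par}
\newenvironment{pf}[1]{\def\pfname{#1}\medskip\par\noindent{\it Proof of #1.}\enspace}
 {\ {\sl Q.E.D.}\,(\pfname)\medskip\par}
\newcommand{\M}{\mathbf{M}}
\newcommand{\calm}{\mathcal{M}}
\newcommand{\caln}{\mathcal{N}}
\newcommand{\shl}{\mathtt{shl}}
\newcommand{\shr}{\mathtt{shr}}
\newcommand{\pos}{\mathtt{pos}}
\newcommand{\nxt}{\mathtt{next}}
\newcommand{\ini}{\mathtt{start}}
\newcommand{\fin}{\mathtt{stop}}

\title{Exponentially Stronger Lower Bounds\\ for RAMs and Quantifier Elimination}
\author{Claude}
\date{Autonomous unpublished manuscript}

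\begin{document}
\maketitle

\noindent{\bf Abstract.}
Let $\M_d$ be the structure of words of length $n=2^d$ with the arithmetic and
boolean operations of a RAM, including multiplication and division. Ajtai
proved that for some term $F(x,y)$, deciding whether $F(x,y)=0$ is solvable in
$x$ requires terms of depth $\Omega((\log\log n)^{1/2})$, and RAM time
$\Omega((\log\log n)^{1/2}/\log\log\log n)$, for infinitely many $n$.

We raise these bounds to $\Omega((\log n)^{1/2})$ and
$\Omega(\log n/\log\log n)$. The new bounds hold for all but an arbitrarily
small fraction of the values of $d$. The program may depend on $n$ and may have
$n^{\gamma}$ bits, for any fixed $\gamma<1$. The term $F$ is explicit: the
problem is to fill in the missing digits of one multiplication.

Both results come from tradeoffs. If multiplications and divisions are nested
only a bounded number of times, then the term must have length $n^{\Omega(1)}$
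and depth $\Omega(\log n)$. A depth bound of larger order would separate $NP$
from nonuniform $NC^1$. A program that executes $o(\log n/\log\log n)$
multiplications and divisions needs time $\Omega((\log n)^2/\log\log n)$.

\section{Introduction}

\subsection{Motivation and earlier work}

Suppose that a RAM can test in constant time whether a word $x$ solves a
problem described by a word $y$. How long does it need to find out whether $y$
has a solution? Ajtai showed in \cite{Ajt12} that constant time is not always
enough. In \cite{Ajt13} he obtained the first quantitative bounds, which are
quoted in the abstract. In logical terms they bound from below the depth of the
formulas that result from eliminating one existential quantifier. We are not
aware of any later improvement. Ajtai also showed that such problems can be
$NP$-complete, so their true complexity is presumably far larger.

The proof in \cite{Ajt13} is an indirect diagonalization, modelled on that of
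Paul, Pippenger, Szemer\'edi and Trotter \cite{PPST}. So is ours, and we keep
Ajtai's plan of removing one block of quantifiers at a time while the word
length grows. The other source of our proof is the work on time-space tradeoffs
for satisfiability, begun by Kannan \cite{Kan} and Fortnow \cite{For} and
surveyed in \cite{vM}. Fortnow combined Nepomnja\v{s}\v{c}i\u{\i}'s simulation
of small space by alternation \cite{Nep} with the removal of an unbounded
number of alternations. He showed in this way that satisfiability cannot have
both an algorithm with time $n^{1+o(1)}$ and an algorithm with logarithmic
space. Our Theorem~\ref{general} is a quantitative and nonuniform version of
that argument.

The time-space tradeoffs themselves do not answer our question. One word is as
long as the whole input, so even a constant time program uses linear space.
Related size-depth bounds are known for uniform circuits. Allender and Kouck\'y
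\cite{AK} proved that uniform threshold circuits of fixed depth need size
$n^{1+\Omega(1)}$ for satisfiability, and Lipton and Williams \cite{LW} proved
bounds for quantified boolean formulas. The result of \cite{AK} is the closest
analogue of Corollary~\ref{bounded} below.

Two further facts connect Fortnow's method to the structures $\M_d$. First, a
single equation over $n$-bit words can describe a nondeterministic computation
of length $n/(\log n)^{O(1)}$. The encoding of Turing machines in \cite{Ajt13}
has polynomial overhead, which would be too much here. Second, a term without
multiplication and division can be evaluated in polynomial time with only
$O(\log n)$ bits of memory per symbol, whatever its depth is.

\subsection{Statement of the results}

Throughout the paper $n=2^d$ with $d\ge2$, and logarithms have base $2$.

\begin{definition}
1. The universe of $\M_d$ is $\{0,\dots,2^n-1\}$. The language $\calm$ of
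\cite{Ajt13} has the constants $0$, $1$, $-1=2^n-1$ and $\mathbf n=n$. Its
operations are $+$ and $\times$ modulo $2^n$, the quotient
$x\div y=\lfloor x/y\rfloor$ with $x\div0=0$, the power
$\mathbf p(x)=\min\{2^x,2^n-1\}$, $\min$, $\max$, bitwise conjunction $\cap$
and bitwise negation $\caln$. We write $x-y$ for $x+\caln(y)+1$.

2. The language $\calm^+$ has in addition bitwise disjunction and the shifts
$\shl(x,u)=x2^u\bmod 2^n$ and $\shr(x,u)=\lfloor x/2^u\rfloor$. The operations
$\times$ and $\div$ are {\em heavy}, and all others are {\em light}. Our lower
bounds are for $\calm^+$, so they hold for $\calm$ too.

3. Write $y\in\M_d$ as $y_0+y_1H+y_2H^2+y_3H^3$, where $H=2^{n/4}$ and
$0\le y_i<H$. Both $H=\mathbf p(\mathbf n\div(1+1+1+1))$ and
$y_i=(y\div H^i)\cap(H-1)$ are terms of $\calm$. We put
\[
 F(x,y)=\bigl(((x\cap y_0)\times y_1)\cap y_2\bigr)-y_3,\qquad
 S_d=\{y\mid \M_d\models\exists x,\ F(x,y)=0\}.
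\]
\end{definition}

Thus $y$ gives one factor of a product, the places where the other factor may
have ones, and some digits of the product. A fixed program tests $F(x,y)=0$ in
constant time.

We begin with RAMs. Let $N_n$ be the machine of \cite{Ajt13}, which has $2^n$
memory cells of $n$ bits, with the operations of $\calm^+$ as its arithmetic
instructions. A program is a list of words placed in the first memory cells,
and its size is the number of bits needed to write down this list. It may
contain precomputed data. Section~\ref{ram} gives the details.

\begin{theorem}\label{ramthm}
For all $\gamma<1$ and $\delta>0$ there is an $\epsilon>0$ with the following
property. If $X$ is sufficiently large, then for all but at most $\delta X$
integers $d\in[X,2X]$, every program $Q$ of size at most $n^\gamma$ that
decides membership in $S_d$ on $N_n$ satisfies (i) and (ii).

(i) On some input $Q$ takes more than $\epsilon\log n/\log\log n$ steps.

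(ii) If $Q$ never takes more than $\epsilon(\log n)^2/\log\log n$ steps, then
on some input it executes more than $\epsilon\log n/\log\log n$
multiplications and divisions.
\end{theorem}

Part (i) strengthens Theorems 1 and 2 of \cite{Ajt13}. There the time bound is
\[
 \epsilon(\log\log n)^{1/2}/\log\log\log n,
\]
and a nonuniform program may be no longer than this.

\begin{definition}
A term $G(y)$ {\em decides} $S_d$ if $S_d=\{y\mid\M_d\models G(y)=0\}$. We
regard a term as a tree. Its {\em length} is the number of nodes. Its
{\em depth} is the largest number of operations on a path from the root to a
leaf, and its {\em multiplicative depth} is the largest number of heavy
operations on such a path.
\end{definition}

The next theorem strengthens Theorems 3 and 4 of \cite{Ajt13}, where the bound
is $\epsilon(\log d)^{1/2}$ for infinitely many $d$.

\begin{theorem}\label{depththm}
For every $\delta>0$ there is an $\epsilon>0$ with the following property. If
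$X$ is sufficiently large, then for all but at most $\delta X$ integers
$d\in[X,2X]$, every term of $\calm^+$ that decides $S_d$ has depth greater than
\[
 \epsilon\, d^{1/2}=\epsilon(\log n)^{1/2}.
\]
The same holds for quantifier-free formulas equivalent to
$\exists x,\ F(x,y)=0$ in $\M_d$, where the depth counts connectives as well as
operations.
\end{theorem}

It is a special case of a tradeoff between length and multiplicative depth.

\begin{theorem}\label{tradeoff}
There is a constant $C$ such that for all integers $X\ge2$, $\mu\ge0$ and
$s\ge1$, there are at most $C(\mu+1)\log(sX)$ integers $d\in[X,2X]$ for which
$S_d$ is decided by a term of $\calm^+$ with length at most $s$ and
multiplicative depth at most $\mu$.
\end{theorem}

\begin{corollary}\label{bounded}
For all $\mu$ and $\delta>0$ there is an $\epsilon>0$ with the following
property. If $X$ is sufficiently large, then for all but at most $\delta X$
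integers $d\in[X,2X]$, every term of multiplicative depth at most $\mu$ that
decides $S_d$ has length greater than $n^\epsilon$ and depth greater than
$\epsilon\log n-1$.
\end{corollary}

The order of this depth bound cannot be improved without settling a major open
problem.

\begin{theorem}\label{npthm}
Deciding whether a given string of $2^d$ bits belongs to $S_d$ is
$NP$-complete. If $NP$ is contained in nonuniform $NC^1$, then $S_d$ is decided
by terms of $\calm$ of depth $O(\log n)$, and also by terms of $\calm^+$ of
depth $O(\log n)$ and multiplicative depth $0$.
\end{theorem}

The natural goal is therefore the depth bound $\Omega(\log n)$ for all terms.
We reach it only for bounded multiplicative depth. For unrestricted terms a
quadratic gap remains. We also do not know whether the exceptional values of
$d$ can be removed.

The lower bounds are derived from a theorem about Turing machines. It concerns
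computations that are divided into rounds, where each round can be done in two
ways: in small space, or in nearly linear time.

\begin{definition}
1. For a $0,1$-string $z=z_1\dots z_l$ let $\bar z=1z_11z_2\dots1z_l0$. A list
of strings is encoded as $\langle z,z',\dots\rangle=\bar z\bar z'\cdots$. An
element of $\M_d$ is written with $n$ bits, the least significant first.

2. A {\em transducer} is a deterministic multitape Turing machine with a
two-way read-only input tape and a write-only output tape. An {\em interpreter}
is a triple $(A,B,a)$, where $A$ and $B$ are transducers and $a$ is a positive
integer.

3. Fix an interpreter. A string $\pi$ {\em decides $S_d$ in $D$ rounds with
overhead $s$} if for every $y\in\M_d$ there are $0,1$-strings
$w_0=\langle\pi,y\rangle,w_1,\dots,w_D$ with the following properties.

(I1) For $j<D$, the machine $A$ computes $w_{j+1}$ from $w_j$ in at most $n^a$
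steps, using at most $n^{1/4}$ work cells.

(I2) For $j<D$, the machine $B$ computes $w_{j+1}$ from $w_j$ in at most $sn$
steps.

(I3) $w_D=1$ if $y\in S_d$, and $w_D=0$ otherwise.
\end{definition}

\begin{theorem}\label{general}
For every interpreter and every $\gamma<1$ there is a constant $C$ such that
for all integers $X\ge2$ and $D,s\ge1$, there are at most $CD\log(sX)$ integers
$d\in[X,2X]$ for which some string of length at most $2^{\gamma d}$ decides
$S_d$ in $D$ rounds with overhead $s$.
\end{theorem}

\section{Sketch of the proof of Theorem \ref{general}}

Call $d$ {\em easy} if a string as in Theorem~\ref{general} exists for $d$. If
there are too many easy integers, then we can choose easy integers
$d_0>d_1>\dots>d_k$ with large gaps, where $k$ is a constant multiple of $D$.
Let $\pi_0,\dots,\pi_k$ be the corresponding strings. We use the names given in
\cite{Ajt13} for the three parts of the argument.

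\medskip\noindent{\it Simulation.}
The outcome of the computation of $\pi_0$ is the value of a game with $k$
moves. Each move has about $2^{d_0/2}$ bits, far fewer than a word. To name the
winner, the referee needs only one bit of the input. This part uses the machine
$A$.

\medskip\noindent{\it Collapsing.}
Suppose that $\pi_{j+1}$ can tell who wins from a position reached after $j+1$
moves. A nondeterministic machine can then tell who wins after $j$ moves: it
guesses the next move and runs $\pi_{j+1}$, using the machine $B$. This
computation is described by one equation $F(x,y)=0$ in $\M_{d_j}$, provided
that $d_j-d_{j+1}\ge\log s+c\log X$ for a suitable constant $c$. Hence $\pi_j$
can tell who wins after $j$ moves.

\medskip\noindent{\it Diagonalization.}
In the end we get a word $y^*\in\M_{d_0}$ that belongs to $S_{d_0}$ iff the
first player wins. Any single bit of $y^*$ is easy to compute, so the game can
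be about the computation of $\pi_0$ on $y^*$ itself. We let the first player
claim that $\pi_0$ rejects $y^*$, and obtain a contradiction.

\medskip
The chain needs room for $O(D)$ gaps of size $O(\log(sX))$. A term of depth $D$
may have length exponential in $D$. The total is then $O(D^2+D\log X)$, which
explains the square root in Theorem~\ref{depththm}.

\section{Existential definitions of computations}

\subsection{Shift systems}

\begin{definition}
A {\em shift system} of length $T$ and size $J$ has as unknowns $J$ functions
$v_0,\dots,v_{J-1}$ from the integers to $\{0,1\}$ that vanish outside $[0,T)$.
It has $J$ equations. Equation $k$, for $0\le k<J$, consists of a function
$f_k:[0,T)\to\{0,1\}$ and a list $E_k$ of at most four pairs $(i,h)$ with
$0\le i<J$ and $|h|<T$. A pair may be repeated. The equation requires that
\[
 \Bigl\lfloor\,\frac12\sum_{(i,h)\in E_k}v_i(t+h)\Bigr\rfloor\equiv f_k(t)
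 \pmod 2\qquad\text{for all integers }t\in[0,T).
\]
\end{definition}

One multiplication evaluates all these sums. The method is Kronecker's
substitution, which is also behind the parallel multiplication in \cite{Ajt13}.

\begin{lemma}\label{kron}
Consider a shift system with $72TJ^2\le n$. Let $L=2TJ$, and let $y$ be the
word with the quarters
\begin{align*}
 y_0&=\sum_{i<J}\sum_{t<T}8^{2Ti+t},&
 y_1&=\sum_{k<J}\ \sum_{(i,h)\in E_k}8^{3Lk+L-2Ti-h},\\
 y_2&=\sum_{k<J}\sum_{t<T}2\cdot8^{3Lk+L+t},&
 y_3&=\sum_{k<J}\sum_{t<T}2f_k(t)\,8^{3Lk+L+t}.
\end{align*}
Then $y\in S_d$ iff the system has a solution.
\end{lemma}

\begin{pf}{Lemma \ref{kron}}
We work in base $8$. Since $0<L-2Ti-h<2L$ for all pairs $(i,h)$, each of the
four numbers is less than $8^{3LJ}=2^{18TJ^2}\le2^{n/4}$. So $y$ is well
defined, and the product in $F$ does not overflow.

The possible values of $x\cap y_0$ are exactly the numbers
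$\xi=\sum_{i,t}v_i(t)8^{2Ti+t}$, one for each assignment to the unknowns. Each
block of $T$ digits in $\xi$ is followed by $T$ zeros. Hence for $0\le t<T$ and
$|h|<T$, the digit of $\xi$ at place $2Ti+t+h$ is $v_i(t+h)$. Here digits at
negative places count as $0$.

The $k$th inner sum in $y_1$ contributes at most four shifted copies of $\xi$
to $\xi y_1$, all within the places $[3Lk,3Lk+3L)$. These intervals are
disjoint and the digits of $\xi$ are at most $1$, so there are no carries. The
digit of $\xi y_1$ at place $3Lk+L+t$ is therefore
$\sum_{(i,h)\in E_k}v_i(t+h)$. The mask $y_2$ selects the bit of weight $2$ in
each of these digits, and $F(x,y)=0$ says that this bit is always $f_k(t)$.
\end{pf}

\subsection{Turing machines}

The next lemma uses standard ideas. A computation is checked by rearranging a
list of records, as in \cite{GS} and \cite{BEGKN}, and the rearrangement is
checked by a routing network, as in \cite{PS}. We need the following theorem of
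Bene\v{s} \cite{Ben}, in which $\oplus$ is bitwise addition modulo $2$. Let
$e_1,\dots,e_{2m-1}$ be the sequence $0,1,\dots,m-1,\dots,1,0$. Then every
permutation of $[0,2^m)$ is a product of $2m-1$ permutations, the $r$th of
which swaps some of the pairs $\{t,t\oplus2^{e_r}\}$ and fixes all other
points.

\begin{lemma}\label{system}
To every nondeterministic multitape Turing machine $K$, integer $m\ge1$ and
string $z$ one can assign a shift system of length $T=2^m$ with the following
properties, where $c_0$ depends only on $K$.

(i) The size $J=J(K,m)$ is at most $(m+1)^{c_0}$. The values
$f_0(0),\dots,f_0(T-1)$ are the first $T$ bits of $\bar z000\ldots$, and
nothing else depends on $z$. One algorithm computes $J$, $E_k$ and, for
$k\ge1$, $f_k(t)$ from $K,m,k,t$. For fixed $K$ its time is polynomial in $m$.

(ii) If the system has a solution, then $K$ accepts $z$.

(iii) If $K$ accepts $z$ within $\tau$ steps and $c_0(\tau+|z|+1)\le T$, then
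the system has a solution.
\end{lemma}

\begin{pf}{Lemma \ref{system}}
We replace $K$ by a nondeterministic finite automaton $\hat K$ with finitely
many stacks. It starts in state $0$ with empty stacks. In step $t=0,1,\dots$ it
reads the next bit of $\bar z000\ldots$. A transition specifies the old state,
the bit read, the new state, and at most one stack action. The action either
pushes a given symbol on a given stack or pops a given symbol from it. The
automaton copies $z$ to a stack and then simulates $K$, with two stacks for
each tape. If $K$ accepts, $\hat K$ empties the stacks and enters a final
state, where it idles. This costs a constant factor in time.

For each $t\in[0,T)$ we introduce a record. It contains a transition
$\theta_t$, a state $q_t$, and a pointer $p_{t,j}\in[0,T]$ for each stack $j$.
Put $q_{-1}=p_{-1,j}=0$. The intended value of $p_{t,j}$ is $0$ if stack $j$ is
empty after step $t$, and $u+1$ if its top symbol was pushed in step $u$. Define
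\begin{align*}
 U_t&=(t+1,\,j,\,\sigma,\,p_{t-1,j})&&\text{if $\theta_t$ pushes $\sigma$ on stack $j$},\\
 V_t&=(p_{t-1,j},\,j,\,\sigma,\,p_{t,j})&&\text{if $\theta_t$ pops $\sigma$ from stack $j$},
\end{align*}
and let these tuples be $(0,0,0,0)$ in the other cases. We impose three
conditions.

\smallskip
(a) $\theta_t$ leads from $q_{t-1}$ to $q_t$ and reads $f_0(t)$. The state
$q_{T-1}$ is final.

(b) If $\theta_t$ does not act on stack $j$, then $p_{t,j}=p_{t-1,j}$. If it
pushes on stack $j$, then $p_{t,j}=t+1$. If it pops from stack $j$, then
$p_{t-1,j}\ne0$.

(c) The sequence $V_0,\dots,V_{T-1}$ is a rearrangement of $U_0,\dots,U_{T-1}$.
\smallskip

An accepting run of $\hat K$ with $T$ steps satisfies them with the intended
pointers. Indeed, every pushed symbol is popped exactly once, and the two steps
have the same tuple.

Conversely, assume (a), (b) and (c). We show by induction on $t$ that
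$\theta_0,\dots,\theta_t$ is a legal run and that the pointers have their
intended values. Only a pop needs an argument. Suppose that $\theta_t$ pops
$\sigma$ from stack $j$. By (b) and the inductive assumption the stack is not
empty, and $p_{t-1,j}=u+1$, where its top symbol was pushed in step $u$. The
only member of the sequence $U$ with first entry $u+1$ is $U_u$, so $V_t=U_u$
by (c). Hence $\sigma$ is the top symbol, and $p_{t,j}=p_{u-1,j}$ is the
correct new pointer. The run ends in the final state, so $K$ accepts $z$.

To express (c), we add to record $t$ tuples $U_{t,r}$ for $0\le r\le2m-1$ and
bits $\beta_{t,r}$ for $1\le r\le2m-1$. We require that $U_{t,0}=U_t$ and
$U_{t,2m-1}=V_t$. For $r\ge1$ and $t'=t\oplus2^{e_r}$ we require that
\[
 \beta_{t,r}=\beta_{t',r},\qquad
 U_{t,r}=\begin{cases}U_{t,r-1}&\text{if }\beta_{t,r}=0,\\
 U_{t',r-1}&\text{if }\beta_{t,r}=1.\end{cases}
\]
By the theorem of Bene\v{s}, the new entries can be chosen to meet these
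requirements iff (c) holds.

A record now has $O(m^2)$ bits. Let the records outside $[0,T)$ be zero. The
requirements at $t$ involve only the bits of $t$, the bit $f_0(t)$, and the
records at $t$ and at $t\pm2^e$ for $0\le e<m$. They are checked by one circuit
of binary NAND gates, the same for all $t$, which can be constructed from $K$
and $m$ in polynomial time.

Take an unknown for the stream $f_0$, one for each bit of $t$, one for each bit
of a record, and one for each gate. An equation with the list $(i,0),(i,0)$
says that $v_i$ is a prescribed function. Such equations fix the stream (this
is equation $0$) and the bits of $t$, and force the output gate to be $1$. For
bits $u,v,w$, the number $\lfloor(u+v+2w)/2\rfloor$ is odd iff $w$ is the NAND
of $u$ and $v$. So each gate is described by one equation with four pairs and
right-hand side $1$. Finally we add unused unknowns or trivial equations to
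make their numbers equal. This gives (i). The system is solvable iff (a), (b)
and (c) can be satisfied, which gives (ii) and (iii).
\end{pf}

\begin{lemma}\label{encode}
To every nondeterministic multitape Turing machine $K$, integer $d$ and string
$z$ one can assign a word $\rho(K,d,z)\in\M_d$ so that the following holds. For
every $K$ there is a $c$ such that, whenever $d\ge c$ and $|z|\le2^d/d^c$:

(i) If $\rho(K,d,z)\in S_d$, then $K$ accepts $z$.

(ii) If $K$ accepts $z$ within $2^d/d^c$ steps, then $\rho(K,d,z)\in S_d$.

(iii) The word $\rho(K,d,z)$ can be computed from $K,d,z$ in time $2^dd^c$, and
any prescribed bit of it in time $(|z|+1)d^c$. The two Turing machines that do
this are independent of $K$.
\end{lemma}

\begin{pf}{Lemma \ref{encode}}
Let $m$ be the largest integer in $[1,d]$ with $72\cdot2^mJ(K,m)^2\le2^d$. For
large $d$ it exists, and $2^m\ge2^d/(144(d+1)^{2c_0})$. It can be found in time
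$d^{O(1)}$ by trying all values. Let $\rho(K,d,z)$ be the word that
Lemma~\ref{kron} assigns to the system of Lemma~\ref{system}. If there is no
such $m$, let it be $0$. Then (i) and (ii) hold if $c$ is large.

The formulas in Lemma~\ref{kron} give any bit of $y_0$, $y_1$ or $y_2$ in time
$d^{O(1)}$. The same is true for $y_3$, apart from the bits $f_0(t)$. One of
these is found by a scan of $z$ with a counter. When the whole word is written,
the bits $f_0(t)$ are needed in increasing order of $t$, so a single scan of
$z$ supplies all of them. This proves (iii).
\end{pf}

\section{Simulation}

In this section and the next an interpreter $(A,B,a)$ is fixed, and constants
may depend on it. For a string $w$ let $w[i]$ be its $i$th bit if
$1\le i\le|w|$, and a blank otherwise. The input head of $A$ stays in
$[0,|w|+1]$.

\begin{definition}
A sequence of strings $w_0,\dots,w_D$ is {\em $Z$-bounded} if each of them has
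length at most $2^{2Z}$, if $w_D\in\{0,1\}$, and if for each $j<D$ the machine
$A$ computes $w_{j+1}$ from $w_j$ in at most $2^{aZ}$ steps with at most
$2^{Z/4}$ work cells.
\end{definition}

The following lemma applies the method of \cite{Nep} to one round after
another.

\begin{lemma}\label{game}
Let $Z$ be a sufficiently large integer, $D\ge1$, $r=4(a+1)$ and $k=2(r+1)D$.
There are an integer $\ell=O(2^{Z/2})$ and a function $R$ on
$(\{0,1\}^\ell)^k$ with the following properties. Each value of $R$ is either
``foul'' or a pair $(i,\sigma)$, where $0\le i\le2^{2Z}+1$ and $\sigma$ is a
bit or a blank. A fixed Turing machine, given $Z$ and $D$, finds $\ell$ and
evaluates $R$ in time $D2^{Z/2}Z^{O(1)}$. For every $Z$-bounded sequence,
$w_D=0$ iff
\begin{equation}\label{qbf}
 \exists u_1\forall u_2\cdots\exists u_{k-1}\forall u_k,\quad
 R(u_1,\dots,u_k)\text{ is a pair }(i,\sigma)\text{ with }w_0[i]=\sigma .
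\end{equation}
\end{lemma}

\begin{pf}{Lemma \ref{game}}
Let $A'$ be the machine that starts with a number $i\le2^{2Z}+1$ on an extra
work tape, runs $A$ while counting its output symbols, and halts with the $i$th
of them as its answer. The answer is a blank if there is no such symbol. Put
$b=2^{\lceil Z/4\rceil}$. On the inputs $w_0,\dots,w_{D-1}$ of a $Z$-bounded
sequence, $A'$ halts within $2^{(a+1)Z}\le b^r$ steps.

A configuration of $A'$ consists of the state, the work tapes with their heads,
and the position of the input head in binary. The configurations that occur can
be written with $\lambda$ bits, where $\lambda$ is a fixed multiple of $b$. Let
$\ini(i)$ be the initial configuration. We identify all halting configurations
with answer $\sigma$, call the result $\fin(\sigma)$, and regard it as its own
successor. Let $\pos(\alpha)\le2^{2Z}+1$ be the position of the input head in
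$\alpha$, and let $\nxt(\alpha,\sigma)$ be the successor of $\alpha$ when the
input symbol is $\sigma$. Wherever this leaves them undefined on
$\{0,1\}^\lambda$, put $\pos(\alpha)=0$ and $\nxt(\alpha,\sigma)=\alpha$. Both
functions are computable in time $O(\lambda^2)$. Write
$\nu_w(\alpha)=\nxt(\alpha,w[\pos(\alpha)])$. For $j\ge1$ we have
\begin{equation}\label{path}
 w_j[i]=\sigma\quad\text{iff}\quad \nu_{w_{j-1}}^{\,b^r}(\ini(i))=\fin(\sigma),
\end{equation}
where the exponent denotes iteration.

Let $\ell=b\lambda$. We view $u_1,\dots,u_k$ as the alternating moves of two
players. Every string of $\ell$ bits is read as one of the choices described
below, and surplus bits are ignored. The first player defends a claim, which at
the start is $w_D[1]=0$. A claim $w_j[i]=\sigma$ with $j\ge1$ is at once
replaced by the right side of (\ref{path}). A claim
$\nu_{w_{j-1}}^{\,b^e}(\alpha)=\beta$ is treated by two moves.

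\smallskip
If $e\ge1$, the first player names
$\alpha_1,\dots,\alpha_{b-1}\in\{0,1\}^\lambda$. Put $\alpha_0=\alpha$ and
$\alpha_b=\beta$. The second player names an $h$ with $0\le h<b$. The new claim
is $\nu_{w_{j-1}}^{\,b^{e-1}}(\alpha_h)=\alpha_{h+1}$.

If $e=0$, the first player names a symbol $\sigma'$. This is a foul if
$\nxt(\alpha,\sigma')\ne\beta$. The move of the second player is ignored. The
new claim is $w_{j-1}[\pos(\alpha)]=\sigma'$.
\smallskip

A claim about a symbol of $w_j$ becomes a claim about a symbol of $w_{j-1}$ in
$2(r+1)$ moves. After $k$ moves the claim has the form $w_0[i]=\sigma$. Let $R$
be ``foul'' if there was a foul, and $(i,\sigma)$ otherwise. Updating the claim
takes time $2^{Z/2}Z^{O(1)}$ per move and needs no knowledge of the strings
$w_j$.

If the current claim is true, the first player names the true configurations or
the true symbol. Then there is no foul, and the next claim is true. Suppose
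that the current claim is false. If $e\ge1$, at least one of the $b$ possible
new claims is false, and the second player can choose it. If $e=0$, either
there is a foul or the new claim is false. Hence (\ref{qbf}) holds iff the
initial claim is true.
\end{pf}

\section{Collapsing and diagonalization, proof of Theorem \ref{general}}

We may assume that $1/2\le\gamma<1$. Given $D$ and $s$, an integer $d$ is
{\em easy} if some string of length at most $2^{\gamma d}$ decides $S_d$ in $D$
rounds with overhead $s$. Let $k=2(r+1)D$, as in Lemma~\ref{game}.

\begin{lemma}\label{window}
There is a constant $c_1$ such that for all sufficiently large integers $Z$ and
all $D,s\ge1$, the interval $[\gamma Z,Z]$ contains at most $(k+1)g$ easy
integers, where $g=\lceil\log s+c_1\log Z\rceil$.
\end{lemma}

\begin{pf}{Lemma \ref{window}}
We first define a nondeterministic machine $K$ that depends only on the
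interpreter. Its inputs have the form
\[
 \langle\kappa,u_1,\dots,u_j\rangle,\qquad
 \kappa=\langle K',Z,D,d_0,\pi_0,\dots,d_k,\pi_k\rangle .
\]
Here $K'$ describes a nondeterministic machine, $0\le j\le k$, and
$u_1,\dots,u_j\in\{0,1\}^\ell$. The behavior of $K$ on other inputs does not
matter.

\smallskip
If $j<k$, then $K$ guesses $u_{j+1}\in\{0,1\}^\ell$ and computes
\[
 y=\rho(K',d_{j+1},\langle\kappa,u_1,\dots,u_{j+1}\rangle).
\]
Starting from $\langle\pi_{j+1},y\rangle$ it applies $B$ exactly $D$ times. It
accepts iff the result is $0$.

If $j=k$, then $K$ computes $R(u_1,\dots,u_k)$. It accepts iff this is a pair
$(i,\sigma)$ such that $\sigma$ is the $i$th symbol of
$\langle\pi_0,\rho(K',d_0,\langle\kappa\rangle)\rangle$. To find this symbol it
computes at most one bit of $\rho(K',d_0,\langle\kappa\rangle)$.
\smallskip

The definition is not circular, because the algorithms in
Lemma~\ref{encode}(iii) take $K'$ as an input. Let $c$ be the constant of that
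lemma for the machine $K$.

Suppose that $[\gamma Z,Z]$ contains more than $(k+1)g$ easy integers, where
$c_1\ge c+2$ will be fixed below. Then $k\le Z$ and $g\le Z$, so $D\le Z$ and
$s\le2^Z$. List the easy integers of the interval as $e_0<e_1<\cdots$, and put
$d_j=e_{(k+1-j)g}$ for $0\le j\le k$. Then
\begin{equation}\label{gaps}
 d_0\le Z,\qquad d_j\ge d_{j+1}+g\quad(j<k),\qquad d_k\ge\gamma Z+g .
\end{equation}
Let $\pi_j$ be a string which shows that $d_j$ is easy. Form $\kappa$ from
these data, with $K'=K$. For this $\kappa$, we call the strings
$\langle\kappa,u_1,\dots,u_j\rangle$ the {\em positions of level $j$}.

\smallskip
{\it The running time of $K$.} Since $\gamma\ge1/2$, every position has length
$O(Z2^{\gamma Z})$. By (\ref{gaps}) we have
$2^{d_j}/d_j^c\ge Z^22^{\gamma Z}$ for every $j$. So for large $Z$,
Lemma~\ref{encode} applies to every position and every $d_j$.

On a position of level $k$, Lemmas \ref{encode}(iii) and \ref{game} bound the
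time of $K$ by $2^{\gamma Z}Z^{O(1)}$. On a position of level $j<k$, reading
the input and guessing take time $2^{\gamma Z}Z^{O(1)}$, computing $y$ takes
time $2^{d_{j+1}}Z^{O(1)}$, and the applications of $B$ take time
$O(Ds2^{d_{j+1}})$ by (I2). Hence there is a constant $c_2\ge0$, independent of
$c_1$, such that every computation on a position of level $j$ has length at
most
\[
 2^{\gamma Z}Z^{c_2}\quad\text{if }j=k,\qquad
 s\,2^{d_{j+1}}Z^{c_2}\quad\text{if }j<k .
\]
We fix $c_1=c+c_2+2$. Since $2^g\ge sZ^{c_1}$, the inequalities (\ref{gaps})
show that in both cases the length is at most $2^{d_j}/d_j^c$. By
Lemma~\ref{encode}, for every position $z$ of level $j$,
\begin{equation}\label{faithful}
 K\text{ accepts }z\quad\text{iff}\quad\rho(K,d_j,z)\in S_{d_j}.
\end{equation}

{\it Collapsing.} Let $W_j(u_1,\dots,u_j)$ be the statement that $K$ accepts
$\langle\kappa,u_1,\dots,u_j\rangle$. The string $\pi_{j+1}$ decides
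$S_{d_{j+1}}$. So (\ref{faithful}) at level $j+1$ and the definition of $K$
give, for $j<k$,
\[
 W_j(u_1,\dots,u_j)\quad\text{iff}\quad
 \exists u_{j+1},\ \neg W_{j+1}(u_1,\dots,u_{j+1}).
\]
As $k$ is even, $W_0$ is equivalent to
$\exists u_1\forall u_2\cdots\exists u_{k-1}\forall u_k,\ W_k(u_1,\dots,u_k)$.

\smallskip
{\it Diagonalization.} Let $y^*=\rho(K,d_0,\langle\kappa\rangle)$, and let
$w_0=\langle\pi_0,y^*\rangle,w_1,\dots,w_D$ be the computation of $\pi_0$ on
$y^*$. We have $|w_0|=O(2^Z)$, and $|w_j|\le s2^{d_0}\le2^{2Z}$ for $j\ge1$ by
(I2). Together with (I1) and (I3) this shows that the sequence is $Z$-bounded.
By the definition of $K$, the statement $W_k$ is the condition that follows the
quantifiers in (\ref{qbf}). Using (\ref{faithful}), Lemma~\ref{game} and (I3)
in this order, we get
\[
 y^*\in S_{d_0}\quad\text{iff}\quad W_0\quad\text{iff}\quad w_D=0
 \quad\text{iff}\quad y^*\notin S_{d_0},
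\]
a contradiction.
\end{pf}

\begin{pf}{Theorem \ref{general}}
Put $Z_0=2X$ and $Z_{i+1}=\lfloor\gamma Z_i\rfloor$. The intervals
$[\gamma Z_i,Z_i]$ with $Z_i\ge X$ cover the integers of $[X,2X]$, and their
number is bounded in terms of $\gamma$. If $X$ is large, each contains
$O(D\log(sX))$ easy integers by Lemma~\ref{window}. The finitely many remaining
values of $X$ are handled by increasing $C$.
\end{pf}

\section{Terms, proofs of Theorems \ref{depththm} and \ref{tradeoff}}

We use two known facts about the product and the integer quotient of two
$n$-bit numbers.

\smallskip
(H1) A transducer computes them in space $O(\log n)$, and hence in polynomial
time. For division this is due to Chiu, Davida and Litow \cite{CDL}; see also
\cite{HAB}.

(H2) A multitape Turing machine computes them in time $O(n\log^2n)$. This
follows from the multiplication algorithm of \cite{SS} and Newton's iteration;
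see \cite[Chapters 7 and 8]{AHU}.
\smallskip

The light operations clearly have both properties. They also have a stronger
one, which lets us put many of them into a single round.

\begin{lemma}\label{light}
Suppose that a Turing machine holds a term of length $s\le n$ without heavy
operations. Suppose that each leaf carries a name of $O(\log n)$ bits, from
which any bit of the word at that leaf can be found in time $n^{O(1)}$ and
space $O(\log n)$. Then the machine can compute any prescribed bit of the value
of the term in time $n^{O(1)}$ and space $O(s\log n)$.
\end{lemma}

\begin{pf}{Lemma \ref{light}}
Call a term {\em plain} if it uses only addition, bitwise operations, and
shifts by explicitly recorded amounts $h\in[0,n]$. The bits of a plain term can
be produced in order, the least significant first. Each node keeps a counter, a
carry bit and a bounded amount of control information, and delivers its next
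bit when its parent asks for it. An addition or a bitwise operation asks each
argument for one bit. A left shift by $h$ delivers $h$ zeros and then passes on
the bits of its argument. A right shift by $h$ discards $h$ bits of its
argument, passes on the other $n-h$, and then delivers zeros. A node has at
most one parent, so it is asked for at most $n$ bits. One pass thus takes time
$n^{O(1)}$ and space $O(s\log n)$.

We make the given term plain, working from the leaves to the root. Consider a
node whose arguments are already plain. If it is $\min$ or $\max$, we compare
the arguments in one pass and replace the node by the proper argument. If it is
a shift by $u$, we find $\min\{u,n\}$ in one pass and record this as the
amount. If it is $\mathbf p(u)$, we find $\min\{u,n\}$ in the same way. We
replace the node by $-1$ if $u\ge n$, and otherwise by the constant $1$ shifted
left by $u$. These changes preserve the value and do not increase the length.
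At most $s+1$ passes are needed in all.
\end{pf}

\begin{pf}{Theorem \ref{tradeoff}}
We may assume that $X$ is large and $s\le2^{X/5}$, since otherwise the bound is
trivial for a large $C$. Let $d\in[X,2X]$, and let $G$ be a term as in the
theorem that decides $S_d$. Let $\pi$ be $G$ in prefix notation. Then
$|\pi|=O(s)\le n^{1/2}$.

The {\em height} of a node of $G$ is the multiplicative depth of its subterm.
We define an interpreter, independent of $G$ and $d$. Its strings consist of
$\langle\pi,y\rangle$ followed by a list of heavy nodes with their values. One
round does the following. If some heavy nodes are missing from the list, it
appends those of them that have the smallest height. If none is missing, it
outputs the single bit $1$ or $0$, according as $G(y)=0$ or not. A string of
one bit is left unchanged. After $\mu+1$ rounds we have the answer required by
(I3). All strings have length $O(sn)$.

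Each argument of a node appended in a round is a term without heavy operations,
whose leaves are constants, $y$, or nodes already listed. When the list is
complete, the same is true of $G$. The machine $A$ evaluates these terms by
Lemma~\ref{light}. For a heavy node it runs the algorithm of (H1), and
recomputes a bit of an argument whenever that algorithm reads it. So $A$ uses
space $O(s\log n)\le n^{1/4}$, and time $n^a$ for an absolute constant $a$.

The machine $B$ evaluates the nodes one by one and stores their values. A node
costs one operation and a bounded number of searches in a list of $O(sn)$ bits.
By (H2) a round takes time $s^2nd^{O(1)}$, so the overhead is $(sX)^{O(1)}$.
Now apply Theorem~\ref{general} with $\gamma=1/2$ and $D=\mu+1$.
\end{pf}

\begin{pf}{Theorem \ref{depththm} and Corollary \ref{bounded}}
A term of depth $h$ has length less than $2^{h+1}$. So if $d\le2X$, a term of
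depth at most $\epsilon d^{1/2}$ meets the bounds of Theorem~\ref{tradeoff}
with $\mu=\lfloor\epsilon(2X)^{1/2}\rfloor$ and $s=2^{\mu+1}$. The number of
$d\in[X,2X]$ for which such a term decides $S_d$ is at most
\[
 C(\mu+1)(\mu+1+\log X)=(2C\epsilon^2+o(1))X .
\]
This is at most $\delta X$ if $2C\epsilon^2<\delta$ and $X$ is large.

A quantifier-free formula can be turned into a term that has value $0$ where
the formula is true and $1$ elsewhere. Replace $t_1=t_2$ by $\min(1,t_1-t_2)$,
conjunction by $\max$, disjunction by $\min$, and the negation of $t$ by
$\caln(t)\cap1$. The depth grows by at most a constant factor, so the statement
about formulas follows with a smaller $\epsilon$.

For the corollary take $s=\lfloor2^{2\epsilon X}\rfloor$. The number of
exceptions is at most $C(\mu+1)(2\epsilon X+\log X)$, which is at most
$\delta X$ if $2C(\mu+1)\epsilon<\delta$ and $X$ is large.
\end{pf}

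\section{Random access machines}\label{ram}

We use only the following description of $N_n$. Besides its $2^n$ memory cells
it has a finite control and a fixed number of registers, among them the
instruction pointer and a register that holds the input. A program is a list of
words, stored at time $0$ in the first cells. The other cells contain $0$. We
encode the list by a string $\pi=\langle\cdots\rangle$, writing each word
without leading zeros, and call $|\pi|$ the size of the program.

Each step, including the fetching and decoding of the instruction, consists of
a bounded number of {\em actions} chosen by the finite control. An action
copies a register, applies an operation or constant of $\calm^+$ to registers,
tests a register for zero, loads or stores the cell whose address is in a
register, or halts with an answer. Heavy operations occur only in
multiplication and division instructions.

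\begin{lemma}\label{ramlemma}
For every $\gamma<1$ there is a $C$ such that for all integers $X\ge2$ and
$0\le\mu\le t\le X^2$, at most $C(\mu+t/X+1)\log X$ integers $d\in[X,2X]$ have
the following property. Some program of size at most $n^\gamma$ decides $S_d$
on $N_n$, and on each input it takes at most $t$ steps, at most $\mu$ of which
are multiplications or divisions.
\end{lemma}

\begin{pf}{Lemma \ref{ramlemma}}
We may assume that $X$ is large. The strings of our interpreter consist of
$\langle\pi,y\rangle$ followed by a log of the actions performed so far. The
entry for an action gives the new state of the control. If the action writes a
word, the entry also gives this word and the register or address that receives
it. These strings have length $O(X^2n)$.

One round performs the next $\lfloor d/8\rfloor$ actions and appends their
entries, but it ends early after the first heavy operation. If the machine
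halts during the round, the output is just the answer bit of (I3). A string of
one bit is left unchanged. So $D=O(\mu+t/X+1)$ rounds suffice for all inputs.

The machine $B$ finds the content of a register or cell by searching the log
for the last write to it. If there is none, it takes the initial content, which
is determined by $\pi$ and $y$. By (H2), a round takes time $nX^{O(1)}$.

The machine $A$ has no room for words. It represents each word and address
written in the current round by a term without heavy operations, whose leaves
are constants or pointers to words on its input tape. An action at most joins
two earlier terms under a new root. So after $i$ actions each term has length
less than $2^{i+1}\le2n^{1/8}$. Tests for zero are done by Lemma~\ref{light}.
For a load, $A$ uses the same lemma to compare the address bit by bit with the
addresses written in this round and with those in the log. It takes the word of
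the latest match. If there is no match, it takes a pointer to the proper word
of $\pi$, or the constant $0$ if the address lies beyond the program.

Once all actions of the round are known, $A$ either writes the answer bit, or
copies its input and prints the new entries by Lemma~\ref{light}. If the last
action is heavy, its result is printed by the algorithm of (H1), with the bits
of the operands recomputed on demand. The machine $A$ holds $O(d)$ terms, so it
uses space $O(d^2n^{1/8})\le n^{1/4}$. Its time is bounded by a fixed power of
$n$. Theorem~\ref{general} with $s=X^{O(1)}$ gives the bound.
\end{pf}

\begin{pf}{Theorem \ref{ramthm}}
A program that violates (i) also violates (ii). If $d\in[X,2X]$, a program that
violates (ii) has the property in Lemma~\ref{ramlemma} with
\[
 t=\lfloor4\epsilon X^2/\log X\rfloor,\qquad
 \mu=\lfloor2\epsilon X/\log X\rfloor .
\]
So there are at most $C(6\epsilon X+\log X)$ such integers $d$. This is at most
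$\delta X$ if $6C\epsilon<\delta$ and $X$ is large.
\end{pf}

\begin{remark}
Multiplication and division were treated only through (H1) and (H2), and any
power of $\log n$ would do in (H2). The lower bounds therefore remain true if
we add, as heavy operations, finitely many further operations that can be
computed in logarithmic space and also in time $n(\log n)^{O(1)}$. Counting the
ones in a word and reversing a word are examples.
\end{remark}

\section{$NP$-completeness and the limit of depth bounds}

\begin{pf}{Theorem \ref{npthm}}
The problem is in $NP$, since $F$ can be evaluated in polynomial time. Let $K$
be a nondeterministic machine whose time is bounded by a polynomial
$p(|z|)\ge|z|$, and let $c$ be its constant in Lemma~\ref{encode}. Given $z$,
take the least $d\ge c$ with $2^d/d^c\ge p(|z|)$. Then $2^d$ is polynomial in
$|z|$, and $z\mapsto\rho(K,d,z)$ is a polynomial time reduction.

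Suppose that $NP$ is contained in nonuniform $NC^1$. Then $y\notin S_d$ is
expressed by a formula of depth $O(\log n)$ in the bits of $y$, built from
binary conjunctions and negations. Bit $i$ of $y$ is $\shr(y,i)\cap1$, and it
is also $(y\div\mathbf p(i))\cap1$. A positive integer $i<n$ can be written as
a balanced sum of ones, of depth at most $\log n$. Replace conjunction by
$\cap$ and the negation of $t$ by $\caln(t)\cap1$. The resulting term has depth
$O(\log n)$ and vanishes exactly on $S_d$. With the first expression for the
bits it has no heavy operations, and with the second it is a term of $\calm$.
\end{pf}

\end{document}
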